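\documentclass[10pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.3in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{pro}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{definition}
\newtheorem{rem}{Remark}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\ud}{\mathrm{d}}
\newcommand{\e}{\varepsilon}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Ein}{Ein}
\DeclareMathOperator{\sn}{sn}
\allowdisplaybreaks

\title{\bf Sharp Bol and sphere covering inequalities on arbitrary domains
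in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

{\noindent\small{\bf Abstract:} We prove Bol's isoperimetric inequality in
every dimension $n\geq4$, for domains of any shape and topology. Suppose that
a complete manifold develops conformally into the sphere, and that the
\emph{average} of its sectional curvatures over each tangent hyperplane is at
most $\kappa\in\R$. Then it satisfies the isoperimetric inequality of the
space form of curvature $\kappa$, with equality only for model balls. We
prove the corresponding inequality for conformal deformations of
Cartan--Hadamard manifolds, of which the generalized Cartan--Hadamard theorem
is the undeformed case. We then obtain a sphere covering inequality in higher
dimensions, a sharp Carleman inequality on arbitrary domains, and the
Euclidean isoperimetric inequality for conformal metrics on $\R^n$ with
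nonpositive $Q$-curvature of any order $2k\geq4$, under a growth condition.
For the scalar curvature the last inequality fails with every constant.

\medskip
\noindent{\bf 2020 MSC:} 53C21, 53C18, 49Q20, 35A23, 35J61}

\section{Introduction}

Let $g=e^{2F}|\ud\xi|^2$ be a smooth metric on the unit disc $\B^2$, with
Gauss curvature $K_g=-e^{-2F}\Delta F$. By the work of Carleman
\cite{Carleman} and of Beckenbach and Rad\'o \cite{BR}, the condition
$K_g\leq0$ implies
\begin{equation}\label{Carleman}
4\pi\int_\Omega e^{2F}\leq\Big(\int_{\partial\Omega}e^{F}\Big)^2
\end{equation}
for every smooth domain $\Omega\Subset\B^2$. Huber \cite{Huber} admitted
curvature of both signs, with a constant that depends on the integral of
$K_g^+$. Under a pointwise upper bound the sharp statement is the following.

\begin{thmA}[Bol \cite{Bol}]
If $K_g\leq\kappa$, then every smooth simply connected domain
$\Omega\Subset\B^2$ satisfies
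$|\partial\Omega|_g^2\geq|\Omega|_g\,(4\pi-\kappa|\Omega|_g)$.
\end{thmA}

Nothing is assumed here about the shape of $\Omega$. This is the reason for
the role of Theorem A in both analysis and geometry.

In analysis, $\Omega$ is usually a superlevel set of an unknown function.
Gui and Moradifam applied Theorem A to such sets and found the sphere
covering inequality, which they used to prove the Chang--Yang conjecture on
$\Sp^2$.

\begin{thmB}[Gui--Moradifam \cite{GM}; see also \cite{GHM}]
Let $g_i=e^{2F_i}|\ud\xi|^2$, $i=1,2$, be smooth metrics on the closure of a
smooth bounded simply connected planar domain $\Omega$, with
$(1-K_{g_2})g_2\geq(1-K_{g_1})g_1\geq0$. If $F_2>F_1$ in $\Omega$ and
$F_2=F_1$ on $\partial\Omega$, then $|\Omega|_{g_1}+|\Omega|_{g_2}\geq4\pi$.
\end{thmB}

In geometry, the extension of Theorem A for $\kappa\leq0$ under a
\emph{sectional} curvature bound was known as the Cartan--Hadamard
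conjecture. Kleiner \cite{Kleiner} settled dimension three. For $\kappa=0$,
Croke \cite{Croke} settled dimension four, and Chen, Ghomi and Wang
\cite{CGW} all dimensions from three to nine. The general case was obtained
this year.

\begin{thmC}[OpenAI \cite{OpenAI}; see also \cite{ADNR}]
In a complete simply connected manifold with sectional curvature at most
$\kappa\leq0$, a set of finite volume has at least the perimeter of a ball of
the same volume in the space form of curvature $\kappa$.
\end{thmC}

Less is known under the weaker curvature conditions of conformal geometry.
Hang, Wang and Yan \cite{HWY} extended \eqref{Carleman} to scalar-flat
conformal metrics when the domain is a round ball. Chen, Gui and Zhang
\cite{CGZ} proved weighted Carleman and Huber inequalities for the
$Q$-curvature, again for the ball itself. Y.~Wang \cite{Wang} treated all
domains for normal metrics on $\R^n$, without the sharp constant. Li and Xu
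\cite{LX} obtained sharp constants when the top order $Q$-curvature has one
sign, by showing that the sectional curvature then has the same sign. The
higher order Bol inequalities of Li and Wei \cite{LW} concern the total
volume. Chen, Gui and Zhang ask which curvature conditions give
isoperimetric inequalities in higher dimensions, and they point to Theorems A
and B as a main motivation.

We show that a bound on the Einstein tensor is such a condition. It gives
versions of both Theorem A and Theorem B, and it allows sectional curvatures
that are much larger than $\kappa$.

\subsection{High dimensional Bol inequality}

Throughout, $n\geq4$ and $m=n-1$. Manifolds are smooth and connected, and may
have boundary. Completeness is meant in the metric sense. The mean curvature
$H$ is the average of the principal curvatures, and it is positive for the
boundary of a Euclidean ball. We write $|E|$ for the volume of a set and
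$|\partial E|$ for its perimeter, including any part that lies in the
boundary of the manifold. Let $V_\kappa\in(0,\infty]$ be the volume of the
simply connected space form of dimension $n$ and curvature $\kappa$. Let
$I_\kappa(V)$, $0\leq V\leq V_\kappa$, be the perimeter of a geodesic ball of
volume $V$ in it. Put
\[
\Ein_g=\Ric_g-\tfrac12R_g\,g,\qquad
\E_\kappa(g)=\Ein_g+\binom{n-1}{2}\kappa\,g .
\]
If $\nu,e_1,\dots,e_m$ is an orthonormal basis, then
$-\Ein_g(\nu,\nu)=\sum_{i<j}K_g(e_i,e_j)$. Thus $\E_\kappa(g)\geq0$ says that
the average sectional curvature of every tangent hyperplane is at most
$\kappa$.

\begin{thm}\label{Thm1}
Let $(M^n,g)$ be complete, with boundary empty or of nonnegative mean
curvature, and let $\kappa\in\R$. Suppose that there is a conformal local
diffeomorphism $\Phi:M\to\Sp^n$ and that $\E_\kappa(g)\geq0$. Then every
bounded set $E\subset M$ of finite perimeter with $|E|\leq V_\kappa$
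satisfies
\begin{equation}\label{Bol}
|\partial E|\geq I_\kappa(|E|).
\end{equation}
If $0<|E|<V_\kappa$, equality holds only if $E$ agrees, up to a null set,
with a smooth domain isometric to a geodesic ball of the space form.
\end{thm}

The map $\Phi$ exists for conformal metrics on $\B^n$, $\R^n$, $\Sp^n$ or any
of their subdomains. It also exists on every simply connected locally
conformally flat manifold \cite{Kuiper}. The sphere can be replaced by a
manifold that is not conformally flat.

\begin{thm}\label{Thm2}
Let $(M^n,g)$ be complete, with boundary empty or of nonnegative mean
curvature, and let $\kappa\in\R$. Let $(N^n,g_0)$ be a complete simply
connected manifold without boundary, with sectional curvature at most
$\kappa_0\leq0$. Suppose that there is a conformal local diffeomorphism
$\Phi:M\to N$ such that
\begin{equation}\label{Hyp}
\E_\kappa(g)\geq\Phi^*\E_{\kappa_0}(g_0).
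\end{equation}
Then \eqref{Bol} holds for every bounded set $E\subset M$ of finite perimeter
with $|E|\leq V_\kappa$.
\end{thm}

For $M=N$, $g=g_0$ and $\kappa=\kappa_0$, this is Theorem C for bounded sets
in dimensions $n\geq4$.

\begin{rem}
The manifolds in Theorem \ref{Thm1} need not be contractible, even for
$\kappa<0$. For $1\leq j\leq n-1$, the product $\Sp^j\times\Hy^{n-j}$ is
conformal to a domain in $\Sp^n$. Its Schouten tensor has the eigenvalue
$\frac12$ with multiplicity $j$, and $-\frac12$ with multiplicity $n-j$. So
\eqref{Bol} holds with $\kappa=(2j+1-n)/(n-1)$. In particular,
$\Sp^j\times\Hy^{n-j}$ satisfies the Euclidean isoperimetric inequality when
$2j<n$. It does not when $2j>n$, since its scalar curvature is then positive.
The flat cylinder $\Sp^1\times\R^{n-1}$ shows that the existence of $\Phi$
cannot be dropped.
\end{rem}

\begin{rem}
Let $A_g$ be the Schouten tensor. If $R_g\leq0$ and $\sigma_2(A_g)\geq0$, then
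$|A_g|\leq-\tr A_g$, and hence $\E_0(g)\geq0$. So Theorem \ref{Thm1} applies
to the closure of the negative cone of the $\sigma_2$-curvature.
\end{rem}

\subsection{High dimensional sphere covering inequality}

Our next result is the counterpart of Theorem B. For the second metric only
the scalar curvature enters.

\begin{thm}\label{Thm3}
Let $(M,g_1)$ satisfy the hypotheses of Theorem \ref{Thm1} or Theorem
\ref{Thm2} with $\kappa=1$. Let $\Omega$ be a nonempty bounded open subset of
the interior of $M$. Let $g_2=\varphi^{\frac4{n-2}}g_1$, where
$\varphi\in C^\infty(\Omega)\cap C(\overline\Omega)$ satisfies $\varphi>1$ in
$\Omega$ and $\varphi=1$ on $\partial\Omega$. If
\begin{equation}\label{Deficit}
\big(n(n-1)-R_{g_2}\big)g_2\geq\big(n(n-1)-R_{g_1}\big)g_1
\quad\text{in }\Omega,
\end{equation}
then
\begin{equation}\label{SCI}
|\Omega|_{g_1}+|\Omega|_{g_2}\geq|\Sp^n|.
\end{equation}
\end{thm}

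Equality is attained when $(\Omega,g_1)$ is a cap of the unit sphere smaller
than a hemisphere, and $(\Omega,g_2)$ is isometric to the complementary cap.

\subsection{Carleman inequality and $Q$-curvature}

A smooth function $f$ on an $n$-manifold is called
\emph{$(n-1)$-plurisubharmonic} if $\tr_\Pi\nabla^2f\geq0$ for every tangent
hyperplane $\Pi$; see \cite{HL}. Equivalently, $\Delta f$ is at least the
largest eigenvalue of $\nabla^2f$. The class is closed under sums and under
composition with convex nondecreasing functions.

\begin{cor}\label{Cor1}
Let $N$ be $\R^n$ or any Cartan--Hadamard manifold. Let $D\subset N$ be a
smooth bounded domain whose boundary has positive mean curvature, for example
a geodesic ball. If $f>0$ is smooth and $(n-1)$-plurisubharmonic near
$\overline D$, then every smooth domain $\Omega\subset D$ satisfies
\begin{equation}\label{CarlemanN}
\int_\Omega f^{\frac{2n}{n-3}}\leq\frac{1}{n|\Sp^{n-1}|^{\frac1{n-1}}}
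\Big(\int_{\partial\Omega}f^{\frac{2(n-1)}{n-3}}\Big)^{\frac n{n-1}}.
\end{equation}
\end{cor}

If $F$ is $(n-1)$-plurisubharmonic, the choice $f=e^{(n-3)F/2}$ compares
$\int_\Omega e^{nF}$ with $\int_{\partial\Omega}e^{(n-1)F}$, as in
\eqref{Carleman}.

Now let $k\leq n/2$ be a positive integer. Write a smooth conformal metric on
$\R^n$ as $g=w^{\frac4{n-2k}}|\ud x|^2$ with $w>0$ if $2k<n$, and as
$g=e^{2w}|\ud x|^2$ if $2k=n$. Its $Q$-curvature $Q^{(2k)}_g$ of order $2k$ is
a positive multiple of $(-\Delta)^kw$.

\begin{cor}\label{Cor2}
Let $2\leq k\leq n/2$. If $Q^{(2k)}_g\leq0$ and
$\int_{B_R}|w|\,\ud x=o(R^{n+2})$ as $R\to\infty$, then every smooth bounded
domain $\Omega\subset\R^n$ satisfies
\[
|\partial\Omega|_g^{\,n}\geq n^{n-1}|\Sp^{n-1}|\,|\Omega|_g^{\,n-1}.
\]
\end{cor}

\begin{rem}
For complete normal metrics and $2k=n$, this also follows from \cite{LX} and
Theorem C. For $2k<n$ that argument is not available. For instance, if $k=2$,
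$n\geq5$ and $w=2-(1+|x|^2)^{(4-n)/2}$, then $Q^{(4)}_g<0$, while the radial
sectional curvatures are positive near infinity.
\end{rem}

The case $k=1$ is excluded in Corollary \ref{Cor2} for a good reason, and the
Einstein tensor in Theorem \ref{Thm1} cannot be replaced by its trace.

\begin{pro}\label{Pro1}
For every $\e>0$ there is a bounded set $E$ with
$|\partial E|_g^n<\e|E|_g^{n-1}$ in each of the following situations:
\begin{itemize}
\item[(i)] $g$ is a suitable complete scalar-flat conformal metric on a
domain in $\Sp^n$;
\item[(ii)] $g=w^{\frac4{n-2}}|\ud x|^2$ is a suitable smooth metric on $\R^n$
with $R_g\leq0$, and with $w$ bounded between two positive constants.
\end{itemize}
\end{pro}

We now describe the method and its sources. Following Kleiner \cite{Kleiner}
and Ghomi and Spruck \cite{GS}, we reduce \eqref{Bol} to a lower bound for the
area of a hypersurface with bounded mean curvature. That bound comes from a
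sharp Sobolev inequality on the hypersurface. Sharp inequalities of this
Michael--Simon type were found recently by OpenAI \cite{OpenAI} (see the
discussion in \cite{ADNR}) and by Case and Mengesha \cite{CM}. We claim no
priority for them in Euclidean space or in a Cartan--Hadamard manifold. We
prove the version that we need by the second variation argument of Frank and
Lieb \cite{FL}. Our starting point is that this inequality is conformally
covariant, and that a conformal change enters it only through
$\Ein(\nu,\nu)$. Since our manifolds have no convex exhaustion in general, we
keep the minimizers under control by a slowly growing penalty.

Theorem \ref{Thm3} needs a further argument. In two dimensions the flux of the
conformal factor is bounded by a difference of areas, and this has no analogue
for $n\geq3$. We use instead a Pohozaev quantity to select a level at which a
spherical cap can be glued in.

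Our results concern pointwise curvature bounds. We do not prove a version
with an integral bound, and we do not know whether the condition on the mean
curvature of $\partial M$ can be removed. We also leave out $n=3$, where
$\E_\kappa(g)\geq0$ is a bound on the sectional curvature.

Section \ref{Sec2} constructs the test functions. Section \ref{Sec3} proves
\eqref{Bol}. Section \ref{Sec4} treats the equality case and proves the two
corollaries and Proposition \ref{Pro1}. Section \ref{Sec5} contains the proof
of Theorem \ref{Thm3}. The regularity of minimizers is discussed in the
Appendix.

\section{Conformally invariant test functions}\label{Sec2}

We treat Theorems \ref{Thm1} and \ref{Thm2} together. For Theorem \ref{Thm1},
let $(N,g_0)$ be the unit sphere and $\kappa_0=1$. Then
$\E_{\kappa_0}(g_0)=0$, so \eqref{Hyp} holds in both cases.

The Schouten tensor is
$A_g=\frac1{n-2}\big(\Ric_g-\frac{R_g}{2(n-1)}g\big)$. For $v>0$ put
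\[
T_g(v)=\frac{\nabla^2v}{v}-\frac{|\nabla v|^2+1}{2v^2}\,g .
\]
The transformation law of the Schouten tensor reads
\begin{equation}\label{Schouten}
A_g+T_g(v)=A_{\bar g}-\tfrac12\bar g,\qquad \bar g=v^{-2}g .
\end{equation}

\subsection{Test functions on $N$}

\begin{lem}\label{LemN}
Let $\lambda$ be a compactly supported probability measure on $N$ without
atoms. There are a smooth function $v_0>0$ on $N$ and a smooth map
$\theta:N\to\Sp^n\subset\R^{n+1}$ such that
\begin{equation}\label{Bubble}
\int_N\theta\,\ud\lambda=0,\qquad
\theta^*g_{\Sp^n}\leq v_0^{-2}g_0,\qquad
T_{g_0}(v_0)\geq-\frac{\kappa_0}2g_0 .
\end{equation}
If $N=\Sp^n$, then $\theta$ is a M\"obius transformation and both
inequalities are equalities.
\end{lem}

\begin{proof}
Let $N=\Sp^n$. Hersch's lemma \cite{Hersch,LY} gives a M\"obius
transformation $\theta$ with $\int\theta\,\ud\lambda=0$. Define $v_0$ by
$\theta^*g_{\Sp^n}=v_0^{-2}g_0$. Both $g_0$ and $v_0^{-2}g_0$ have curvature
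one, so \eqref{Schouten} gives $T_{g_0}(v_0)=-\frac12g_0$.

Now let $\kappa_0=-b^2$ with $b\geq0$. For $y\in N$ write $r=d(y,\cdot)$ and
\[
\sn r=\frac{\sinh br}{b},\qquad \varrho=\frac{\cosh br-1}{b^2},
\]
with the limiting values $r$ and $r^2/2$ if $b=0$. For $t>0$ define
\[
v_0=t+\alpha\varrho,\qquad \alpha=\frac{1+b^2t^2}{2t}.
\]
We have $|\nabla\varrho|^2=\sn^2r=2\varrho+b^2\varrho^2$, and
$\nabla^2\varrho\geq(1+b^2\varrho)g_0$ by Hessian comparison. Expanding the
products shows that
\[
2\alpha v_0(1+b^2\varrho)=|\nabla v_0|^2+1+b^2v_0^2 .
\]
This proves the last assertion in \eqref{Bubble}.

Let $e\in T_yN$ be the initial unit vector of the geodesic from $y$ to $x$,
and set
\[
\theta(x)=\Big(\frac{\sn r}{v_0}\,e,\ 1-\frac{\varrho}{tv_0}\Big)
\in T_yN\oplus\R .
\]
Since $\sn^2r+(v_0-\varrho/t)^2=v_0^2$, we can write
$\theta=(e\sin\vartheta,\cos\vartheta)$ with $\vartheta=\vartheta(r)$. The
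derivative of the last component is $-\sn r/v_0^2$, so $\vartheta'=1/v_0$. By
Rauch's theorem,
\[
\theta^*g_{\Sp^n}=v_0^{-2}\big(\ud r^2+\sn^2r\,g_{\Sp^{n-1}}\big)
\leq v_0^{-2}g_0 .
\]

It remains to choose $y$ and $t$. Observe that
\[
\theta=\big(-\alpha^{-1}\nabla_y\log v_0,\ t\,\partial_t\log v_0\big).
\]
So it suffices to show that $\Psi(y,t)=\int\log v_0\,\ud\lambda$ has a minimum
on $N\times(0,\infty)$. We have $v_0\geq t+r^2/(4t)\geq\max\{t,r\}$. Hence
$\Psi\to\infty$ as $t\to\infty$ or as $y$ leaves every compact set, in each
case uniformly in the other variable. Choose $s>0$ such that every ball of
radius $s$ has $\lambda$-measure at most $\frac13$. For $t\leq s/2$,
\[
\Psi(y,t)\geq\frac13\log t+\frac23\log\frac{s^2}{4t},
\]
and this tends to $\infty$ as $t\to0$. So the minimum exists.
\end{proof}

\subsection{Test functions on $M$}

Write $g=e^{2u}\Phi^*g_0$. Given a pair $(v_0,\theta)$ from Lemma \ref{LemN},
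put
\begin{equation}\label{Transplant}
v=e^u\,(v_0\circ\Phi),\qquad \Theta=\theta\circ\Phi .
\end{equation}
In the rest of this section and in Proposition \ref{ProSob}, $\Sigma$ is a
smooth submanifold of $M$ of dimension $\ell\in\{n-1,n\}$. If $\ell=n-1$,
then $\nu$ is a unit normal and $v_\nu=\partial_\nu v$. If $\ell=n$, we set
$H=v_\nu=0$.

\begin{lem}\label{LemM}
Under \eqref{Hyp}, we have $|\nabla^\Sigma\Theta|^2\leq\ell v^{-2}$ and
\begin{equation}\label{Super}
\frac{\Delta_\Sigma v}{v}\geq\frac\ell2\Big[
\frac{|\nabla^\Sigma v|^2+1}{v^2}+\Big(\frac{v_\nu}{v}-H\Big)^2
-H^2-\kappa\Big].
\end{equation}
\end{lem}

\begin{proof}
Since $v^{-2}g=\Phi^*(v_0^{-2}g_0)$, the first claim follows from
\eqref{Bubble}. For the same reason, \eqref{Schouten} gives
$A_g+T_g(v)=\Phi^*\big(A_{g_0}+T_{g_0}(v_0)\big)$. Therefore
\[
T_g(v)+\frac\kappa2g\geq-B,\qquad
B:=\Big(A_g-\frac\kappa2g\Big)-\Phi^*\Big(A_{g_0}-\frac{\kappa_0}2g_0\Big).
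\]
Now $\Ein_g=(n-2)\big(A_g-(\tr_gA_g)g\big)$, and the operation
$B\mapsto(\tr_gB)g$ depends only on the conformal class of $g$. Hence
\begin{equation}\label{EinB}
\E_\kappa(g)-\Phi^*\E_{\kappa_0}(g_0)=(n-2)\big(B-(\tr_gB)g\big).
\end{equation}
So \eqref{Hyp} means exactly that $\tr_\Pi B\leq0$ for every hyperplane $\Pi$.
Averaging over $\Pi$ gives $\tr_gB\leq0$ as well. For both values of $\ell$
we conclude that $\tr_{T\Sigma}T_g(v)\geq-\ell\kappa/2$. Finally, insert
\[
\Delta_\Sigma v=\tr_{T\Sigma}\nabla^2v-\ell Hv_\nu,\qquad
|\nabla v|^2=|\nabla^\Sigma v|^2+v_\nu^2,
\]
and complete the square in $v_\nu$.
\end{proof}

\section{The variational approach}\label{Sec3}

\subsection{A Sobolev inequality on hypersurfaces}

For $\ell\geq3$ put $a_\ell=\ell(\ell-2)/4$. The sharp constant in the
Euclidean Sobolev inequality is $S_\ell=a_\ell|\Sp^\ell|^{2/\ell}$.

\begin{pro}\label{ProSob}
Assume \eqref{Hyp}. Let $\Sigma$ be a smooth submanifold without boundary in
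the interior of $M$, of dimension $\ell\in\{n-1,n\}$, and let
$q=2\ell/(\ell-2)$. Every compactly supported Lipschitz function $f$ on
$\Sigma$ satisfies
\begin{equation}\label{Sobolev}
\mathcal Q(f):=\int_\Sigma|\nabla^\Sigma f|^2+a_\ell(H^2+\kappa)f^2
\geq S_\ell\|f\|_{L^q(\Sigma)}^2 .
\end{equation}
\end{pro}

\begin{proof}
We may treat the components of $\Sigma$ separately. Points have zero capacity
because $\ell\geq3$. So it suffices to consider $f\in H^1_0(D)$, where
$D\subset\Sigma$ is a compact connected smooth domain with
$\partial D\neq\emptyset$.

Take any $v$ as in \eqref{Transplant} and put $U=v^{-(\ell-2)/2}$. By
\eqref{Super},
\[
-\Delta_\Sigma U+a_\ell(H^2+\kappa)U\geq a_\ell v^{-2}U .
\]
Multiplying by $f^2/U$ and integrating by parts, we get
\begin{equation}\label{Ground}
\mathcal Q(f)\geq a_\ell\int_Df^2v^{-2}+\int_DU^2|\nabla^\Sigma(f/U)|^2 .
\end{equation}
In particular, $\mathcal Q$ is coercive on $H_0^1(D)$.

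Let $\mu$ be the infimum of $\mathcal Q(f)$ over $f\in H_0^1(D)$ with
$\|f\|_q=1$, and suppose that $\mu<S_\ell$. By the classical compactness
argument \cite{Aubin,BN}, the infimum is then attained by some $f\geq0$. Let
$\zeta$ be a smooth function with $\int f^q\zeta=0$. The second variation in
the direction $f\zeta$ gives
\[
\mathcal Q(f\zeta)\geq(q-1)\mu\int f^q\zeta^2 .
\]
The Euler--Lagrange equation, tested with $f\zeta^2$, gives
\[
\mathcal Q(f\zeta)=\int f^2|\nabla^\Sigma\zeta|^2+\mu\int f^q\zeta^2 .
\]
Thus
\begin{equation}\label{Second}
\int f^2|\nabla^\Sigma\zeta|^2\geq\frac{4\mu}{\ell-2}\int f^q\zeta^2 .
\end{equation}

Apply Lemma \ref{LemN} to the image under $\Phi$ of the measure with density
$f^q$ on $D$. This image has no atoms. Each of the $n+1$ components of the
resulting map $\Theta$ is admissible in \eqref{Second}. Adding these
inequalities and using $|\Theta|=1$ and Lemma \ref{LemM}, we obtain
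\[
a_\ell\int f^2v^{-2}\geq\mu=\mathcal Q(f).
\]
By \eqref{Ground}, $f/U$ is constant on $D$. Since $f\in H_0^1(D)$ and $U>0$ on
$\partial D$, this forces $f=0$, a contradiction.
\end{proof}

\begin{lem}\label{LemVol}
Under the hypotheses of Theorem \ref{Thm1} or \ref{Thm2}, if
$\partial M=\emptyset$, then $|M|\geq V_\kappa$.
\end{lem}

\begin{proof}
Suppose that $|M|<\infty$. By completeness, there are compactly supported
functions $0\leq f_j\leq1$ with $f_j\to1$ and $\sup|\nabla f_j|\to0$. Inserting
them in \eqref{Sobolev} with $\Sigma=M$ gives
$\kappa|M|^{2/n}\geq|\Sp^n|^{2/n}$. So $\kappa>0$ and $|M|\geq V_\kappa$.
\end{proof}

\subsection{Proof of the inequality in Theorems \ref{Thm1} and \ref{Thm2}}

Write $I=I_\kappa$ and $q=2m/(m-2)$. The boundary of the model ball of volume
$V$ has mean curvature $I'(V)/m$, and
\begin{equation}\label{Model}
\Big(\frac{I'(V)}m\Big)^2+\kappa=\Big(\frac{|\Sp^m|}{I(V)}\Big)^{2/m}.
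\end{equation}
Suppose that \eqref{Bol} fails. Then there are a bounded set $E_0$ and
$\tau\in(0,1)$ with $|\partial E_0|<\tau I(|E_0|)$.

\medskip\noindent\textbf{Step 1: the penalized problem.}
Let $V_1=V_\kappa/2$ if $\kappa>0$, and $V_1=|E_0|$ if $\kappa\leq0$. For
$V\geq0$ define
\[
\bar V=\max\{0,\min\{V,2V_1-V\}\},\qquad J(V)=\tau I(\bar V).
\]
Then $J$ is bounded and continuous, and $J(|E_0|)=\tau I(|E_0|)$. So the
infimum of $|\partial E|-J(|E|)$ over bounded sets is a finite negative number
$-2\eta$.

Fix $o\in M$, and take $o\in\partial M$ if the boundary is nonempty. For
$\e>0$ put $\psi=\e\,d(o,\cdot)$. The set $\{\psi\leq1\}$ is compact. So the
functional
\[
\mathcal F_\e(E)=|\partial E|-J(|E|)+\int_E\psi
\]
has a minimizer $E_\e$ among the subsets of $\{\psi\leq1\}$. Every fixed
bounded set is admissible for small $\e$, and hence
$\limsup_{\e\to0}\mathcal F_\e(E_\e)\leq-2\eta$. It follows that
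\begin{equation}\label{Penalty}
\int_{E_\e}\psi\to0\quad\text{as }\e\to0,
\end{equation}
and that $|\partial E_\e|+\eta\leq J(|E_\e|)$ for small $\e$. Write
$V=|E_\e|$. There is therefore a constant $V_2>0$, independent of $\e$, such
that
\begin{equation}\label{Range}
V_2\leq V\leq2V_1-V_2,\qquad |\partial E_\e|\leq\tau I(\bar V).
\end{equation}

\medskip\noindent\textbf{Step 2: a Sobolev inequality on $\partial E_\e$.}
Put $h=I'(\bar V)/m\geq0$. As $\bar V$ ranges over $[V_2,V_1]$, the number $h$
is bounded, and $h^2+\kappa$ has a positive lower bound by \eqref{Model}.
Choose $\delta\in(0,\frac12)$, independent of $\e$, such that
\[
(h+2\delta)^2+\kappa\leq\tau^{-1/m}(h^2+\kappa).
\]
Let $\Sigma$ be the part of $\partial E_\e$ in $\{\psi<2\delta\}$. The
one-sided derivatives of $J$ at $V$ are at most $mh$ in absolute value. By
Lemma \ref{LemReg}, we have $|H|\leq h+2\delta$ almost everywhere on $\Sigma$.
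By the same lemma, \eqref{Sobolev} holds on $\Sigma$ for Lipschitz functions
$f$ with compact support in $\{\psi<2\delta\}$. H\"older's inequality,
\eqref{Model} and \eqref{Range} give
\[
a_m\int_\Sigma(H^2+\kappa)f^2
\leq a_m\tau^{-1/m}\Big(\frac{|\Sp^m|\,|\partial E_\e|}{I(\bar V)}\Big)^{2/m}
\|f\|_q^2\leq\tau^{1/m}S_m\|f\|_q^2 .
\]
Thus, with $\gamma=(1-\tau^{1/m})S_m>0$,
\begin{equation}\label{Gap}
\gamma\|f\|_{L^q(\Sigma)}^2\leq\int_\Sigma|\nabla^\Sigma f|^2 .
\end{equation}

\medskip\noindent\textbf{Step 3: $\Sigma$ misses the ball
$B=\{\psi<\delta\}$ for small $\e$.}
Otherwise there is a regular point $x\in\Sigma\cap B$. For
$0<r\leq\delta/\e$ put $\omega(r)=r^{-m}|\Sigma\cap B_r(x)|$. Apply
\eqref{Gap} to a function that equals $1$ on $B_{r/2}(x)$, vanishes outside
$B_r(x)$, and has Lipschitz constant $2/r$. This gives
\[
\omega(r)\geq c_1\,\omega(r/2)^{\frac{m-2}m},\qquad c_1=2^{-m}\gamma .
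\]
Since $x$ is regular, $\liminf_{r\to0}\omega(r)>0$. Iteration yields
$\omega(r)\geq c_1^{m/2}$. In particular,
\[
c_1^{m/2}(\delta/\e)^m\leq|\partial E_\e|\leq I(V_1),
\]
which is false for small $\e$.

\medskip\noindent\textbf{Step 4: conclusion.}
The ball $B$ is connected. So, up to a null set, $E_\e$ either misses $B$ or
contains it. In the first case $\int_{E_\e}\psi\geq\delta V_2$, which
contradicts \eqref{Penalty} for small $\e$. So $E_\e$ contains $B$ for all
small $\e$. Then $\partial M=\emptyset$, because otherwise $o$ would belong to
$\Sigma$. The balls $B$ exhaust $M$ as $\e\to0$, and \eqref{Range} gives
$|M|\leq2V_1-V_2<V_\kappa$. This contradicts Lemma \ref{LemVol}, and
\eqref{Bol} is proved.\qed

\section{Classification of extremal domains and applications}\label{Sec4}

\subsection{The equality case in Theorem \ref{Thm1}}

Let $N=\Sp^n$. Suppose that $|\partial E|=I(V)$, where
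$V=|E|\in(0,V_\kappa)$. Extend $I$ by zero beyond $V_\kappa$. By \eqref{Bol},
$E$ minimizes $|\partial F|-I(|F|)$ among bounded sets $F$. Put
\[
\Sigma=\partial E,\qquad h=I'(V)/m,\qquad c=h^2+\kappa .
\]
By Lemma \ref{LemReg}, almost everywhere we have $H=h$ on
$\Sigma\setminus\partial M$ and $0\leq H\leq h$ on $\Sigma\cap\partial M$.
Hence
\[
\int_\Sigma|\nabla^\Sigma f|^2+a_mcf^2\geq S_m\|f\|_q^2
\]
for all Lipschitz $f$. By \eqref{Model}, equality holds for $f=1$. The second
variation gives $\int|\nabla^\Sigma\zeta|^2\geq mc\int\zeta^2$ whenever
$\int\zeta=0$. Choose $(v,\Theta)$ from the normalized area measure of
$\Sigma$, and let $\zeta$ run through the components of $\Theta$. We find
\begin{equation}\label{Balance}
\int_\Sigma(v^{-2}-c)\geq0 .
\end{equation}
Inequality \eqref{Super} holds almost everywhere on $\Sigma$, and it can be
written as
\[
\Delta_\Sigma\log v\geq\frac{m-2}2|\nabla^\Sigma\log v|^2
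+\frac m2\Big[(v^{-2}-c)+\Big(\frac{v_\nu}v-H\Big)^2+(h^2-H^2)\Big].
\]
The left side has integral zero. So equality holds in \eqref{Balance}, and
\[
\nabla^\Sigma v=0,\qquad v_\nu=Hv,\qquad H^2=h^2 .
\]
The last identity implies $H=h$. The differential inequality now reads
$v^{-2}\leq c$, and hence $v^{-2}=c$ on $\Sigma$.

The map $\Theta$ is a local isometry from $(M,v^{-2}g)$ to $\Sp^n$. In the
metric $v^{-2}g$, the hypersurface $\Sigma$ has mean curvature $vH-v_\nu=0$
and area $c^{m/2}|\Sigma|=|\Sp^m|$. Its image is thus a stationary integral
varifold in $\Sp^n$ of mass $|\Sp^m|$. The cone over it is stationary in
$\R^{n+1}$ and has density one at the vertex. By the monotonicity formula,
this cone is a hyperplane of multiplicity one. So $\Sigma$ lies in the
preimage of an equator $S$.

Near a point of $\Sigma$, the characteristic function of $E$ is therefore
constant on each side of a smooth hypersurface. It follows that $E$ is a
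smooth compact domain. The map $\Theta:\Sigma\to S$ is a covering with one
sheet, hence a diffeomorphism. In particular $\Sigma$ is connected, and so is
$E$.

Let $W$ be the component of $\operatorname{int}E\setminus\Theta^{-1}(S)$
adjacent to $\Sigma$. Then $\Theta$ is a proper local diffeomorphism from $W$
to an open hemisphere, so it is a diffeomorphism. The points of the hemisphere
near $S$ already have a preimage in $W$ near $\Sigma$. Thus
$\partial W=\Sigma$ and $E=\overline W$.

We have identified $(E,g)$ with a conformal metric on a hemisphere. On the
boundary this metric is $c^{-1}g_{\Sp^m}$, and the mean curvature is $h$. The
model ball of volume $V$ is a rotationally symmetric conformal metric $g_*$
with the same boundary data. So $g=\varphi^{4/(n-2)}g_*$, with $\varphi=1$ and
$\partial_\nu\varphi=0$ on the boundary. The trace of $\E_\kappa(g)\geq0$ is
$R_g\leq n(n-1)\kappa$, that is,
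\[
-\Delta_{g_*}\varphi\leq a_n\kappa\big(\varphi^{\frac{n+2}{n-2}}-\varphi\big).
\]
If $\kappa\leq0$, the maximum principle gives $\varphi\leq1$. The two volumes
are equal, so $\varphi=1$. If $\kappa>0$, rescale so that $\kappa=1$, and
extend $\varphi$ by $1$ from the model ball to the whole sphere. Multiplying
by $\varphi$ and integrating gives
\[
\int_{\Sp^n}|\nabla\varphi|^2+a_n\varphi^2\leq
a_n\int_{\Sp^n}\varphi^{\frac{2n}{n-2}}=a_n|\Sp^n| .
\]
So $\varphi$ is an extremal of the sharp Sobolev inequality on $\Sp^n$
\cite{Aubin}. Extremals are real analytic, and $\varphi=1$ on an open set.
Hence $\varphi=1$ everywhere. This completes the proof of Theorem
\ref{Thm1}.\qed

\subsection{Carleman inequality and $Q$-curvature}

\begin{proof}[Proof of Corollary \ref{Cor1}]
After enlarging $D$ slightly, we may assume that $\Omega\Subset D$. Let $t$ be
the distance to $\partial D$. Choose a collar $\{t\leq t_0\}$, disjoint from
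$\overline\Omega$, in which $t$ is smooth and its level sets have positive mean
curvature. There $\tr_\Pi\nabla^2t<0$ whenever $\nabla^\Pi t=0$, where
$\nabla^\Pi$ denotes the projection of the gradient to $\Pi$. By compactness,
for large $\Lambda$ and all hyperplanes $\Pi$ over the collar,
\[
\tr_\Pi\nabla^2e^{-\Lambda t}=\Lambda e^{-\Lambda t}
\big(\Lambda|\nabla^\Pi t|^2-\tr_\Pi\nabla^2t\big)\geq0 .
\]
Let $\chi$ be smooth, convex and nondecreasing, vanishing on
$(-\infty,e^{-\Lambda t_0/2}]$, and with $\chi'(1)$ large. Replace $f$ by
$f+\chi(e^{-\Lambda t})$ in the collar. The new $f$ is still positive and
$(n-1)$-plurisubharmonic, it is unchanged on $\overline\Omega$, and it
satisfies $\partial_\nu f\geq0$ on $\partial D$.

Put $g=f^{4/(n-3)}g_0=e^{2u}g_0$ on $M=\overline D$. The boundary of $M$ has
positive mean curvature for $g$. We have
\[
A_g-A_{g_0}=-\nabla^2u+\ud u\otimes\ud u-\tfrac12|\nabla u|^2g_0,
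\]
where the derivatives are taken with respect to $g_0$. For a hyperplane $\Pi$
with unit normal $\nu$, this gives
\[
\tr_\Pi(A_g-A_{g_0})=-\frac{2}{n-3}\,\frac{\tr_\Pi\nabla^2f}{f}
-\frac{n-1}2u_\nu^2\leq0 .
\]
By \eqref{EinB}, condition \eqref{Hyp} holds with $\kappa=\kappa_0=0$. Theorem
\ref{Thm2} now gives \eqref{CarlemanN}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor2}]
We show that $w$ is $(n-1)$-plurisubharmonic. Fix a hyperplane $\Pi$, and
write $\Delta_\Pi=\tr_\Pi\nabla^2$ and $s=n-2k$. The fundamental solution
$\Gamma$ of $(-\Delta)^k$ is a positive multiple of $|x|^{-s}$ if $s>0$, and of
$-\log|x|$ if $s=0$. In both cases there is $C>0$ with
\[
K:=-\Delta_\Pi\Gamma=C|x|^{-s-2}\Big(n-1-(s+2)\frac{|x^\Pi|^2}{|x|^2}\Big),
\]
where $x^\Pi$ is the projection of $x$ to $\Pi$. Since $k\geq2$, this kernel
is locally integrable, and it is nonnegative because
$n-1-(s+2)=2k-3>0$.

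Let $\chi\geq0$ be a smooth cutoff supported in $B_2$ and equal to $1$ on
$B_1$, and put $\chi_R=\chi(\cdot/R)$. Then $(-\Delta)^k(\chi_RK)$ is the sum
of $-\Delta_\Pi\delta_0$ and a function of size $O(R^{-n-2})$ supported in
$B_{2R}$. Therefore
\[
0\geq\int\chi_RK\,(-\Delta)^kw
=-\Delta_\Pi w(0)+O\Big(R^{-n-2}\int_{B_{2R}}|w|\Big).
\]
Letting $R\to\infty$ gives $\Delta_\Pi w(0)\geq0$. By translation, the same
holds at every point.

Write $g=f^{4/(n-3)}|\ud x|^2$. Then $f=w^{(n-3)/(n-2k)}$ if $2k<n$, and
$f=e^{(n-3)w/2}$ if $2k=n$. In both cases $f$ is a convex increasing function
of $w$. Apply Corollary \ref{Cor1} in a large ball.
\end{proof}

\subsection{The scalar curvature}

\begin{proof}[Proof of Proposition \ref{Pro1}]
(i) We use a lattice of Schwarzschild-type necks. Divide the unit cube into
$j^n$ equal cubes with centers $x_i$, and put
\[
w_0(x)=j^{-n}\sum_i|x-x_i|^{2-n},\qquad r=j^{-\frac n{n-2}} .
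\]
The metric $g=w_0^{4/(n-2)}|\ud x|^2$ is scalar-flat. It extends smoothly over
the point at infinity, and it is complete on $\Sp^n\setminus\{x_i\}$. For $j$
and $L$ large, let $E=B_L\setminus\bigcup_i\overline B_r(x_i)$. Note that
$jr\to0$ as $j\to\infty$.

With positive constants depending only on $n$, we have $w_0\geq c$ on the unit
cube and $w_0\leq CL^{2-n}$ on $\partial B_L$. On $\partial B_r(x_i)$ the
$i$-th term of $w_0$ equals $1$, and the sum of the others is bounded by
comparison with the integral of $|x|^{2-n}$. Hence
\[
|E|_g\geq c',\qquad
|\partial E|_g\leq C'(j^nr^{n-1}+L^{1-n})=C'\big(j^{-\frac n{n-2}}+L^{1-n}\big).
\]
This proves (i).

(ii) Remove from $\overline E$ thin open tubes that join each $B_r(x_i)$ to
the exterior of $B_L$. We obtain a compact set $E'$ with connected complement,
whose volume and perimeter are arbitrarily close to those of $E$. By Walsh's
approximation theorem \cite[Chapter 1]{Gardiner}, $w_0$ is a uniform limit on
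$E'$ of harmonic polynomials. Choose such a polynomial $P$ with $P>\eta>0$ on
$E'$, and close enough to $w_0$ that the strict inequality persists for $E'$
in the metric $P^{4/(n-2)}|\ud x|^2$.

Let $G=C\big(1-(2L/|x|)^{n-2}\big)$, with $C$ so large that
$G>\max\{P,\eta\}$ on $\partial B_{4L}$. Define $w_1=\max\{P,\eta,G\}$ in
$B_{4L}$ and $w_1=G$ outside. Then $w_1$ is continuous, bounded, subharmonic
and at least $\eta$, and it equals $P$ near $E'$. A radial mollification of
$w_1$ at a small scale is the required $w$.
\end{proof}

\section{Sphere covering inequality}\label{Sec5}

In this section $q=2n/(n-2)$ and $a=a_n$. Condition \eqref{Deficit} is
equivalent to
\begin{equation}\label{Sub}
-\Delta_{g_1}\varphi\leq a(\varphi^{q-1}-\varphi)\quad\text{in }\Omega .
\end{equation}
If $|\Omega|_{g_1}\geq|\Sp^n|/2$, then \eqref{SCI} is immediate from
$\varphi>1$. So we assume that $|\Omega|_{g_1}$ is the volume of a spherical
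cap of radius $R<\pi/2$. In particular $\partial\Omega\neq\emptyset$, by Lemma
\ref{LemVol}.

\subsection{Reduction to one variable}

We use Talenti's rearrangement argument \cite{Talenti}. Let
$\mu(t)=|\{\varphi>t\}|_{g_1}$. Let $\varphi^*$ be the decreasing
rearrangement of $\varphi$, and put
\[
F(s)=a\int_0^s\big((\varphi^*)^{q-1}-\varphi^*\big).
\]
For almost every $t\in(1,\max\varphi)$, the set $\{\varphi>t\}$ is a smooth
domain compactly contained in $\Omega$. For almost every such $t$,
\eqref{Sub} and the coarea formula give
\[
\int_{\{\varphi=t\}}|\nabla\varphi|\leq F(\mu(t)),\qquad
\int_{\{\varphi=t\}}|\nabla\varphi|^{-1}\leq-\mu'(t).
\]
By \eqref{Bol} with $\kappa=1$ and the Cauchy--Schwarz inequality,
$I_1(\mu)^2\leq-\mu'F(\mu)$. Integration in $t$ gives
\[
0\leq\varphi^*(s_1)-\varphi^*(s_2)\leq\int_{s_1}^{s_2}\frac{F}{I_1^2}\,\ud s
\qquad(s_1<s_2).
\]
Let $\phi(r)$ be the value of $\varphi^*$ at the volume of the cap of radius
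$r$. Then $\phi$ is Lipschitz on $[0,R]$, with $\phi>1$ on $[0,R)$ and
$\phi(R)=1$. It satisfies
\begin{equation}\label{ODE}
0\leq-\phi'\leq p\quad\text{a.e.},\qquad
p(r):=\frac{a}{\sin^{m}r}\int_0^r(\phi^{q-1}-\phi)\sin^ms\,\ud s .
\end{equation}
Put $\mathcal V(r)=|\Sp^m|\int_0^r\phi^q\sin^ms\,\ud s$, so that
$\mathcal V(R)=|\Omega|_{g_2}$. For $0<\rho<1$, let $\mathcal C(\rho)$ be the
volume of the spherical cap of radius $\arcsin\rho$. Then \eqref{SCI} becomes
\begin{equation}\label{Goal}
\mathcal V(R)+\mathcal C(\sin R)\geq|\Sp^n| .
\end{equation}

\subsection{Proof of Theorem \ref{Thm3}}

Define
\[
w=\phi^{\frac2{n-2}},\qquad \beta=\frac2{n-2}\,\frac p\phi,\qquad
\rho=w\sin r,\qquad \sigma=\cos r-\beta\sin r .
\]
By \eqref{ODE},
\begin{equation}\label{Slope}
\rho'\geq w\sigma .
\end{equation}
Our Pohozaev quantity is
\begin{align}
\mathcal M&=\rho^{n-2}(1-\rho^2-\sigma^2)
=\phi^2\sin^nr\,\big(1-w^2+2\beta\cot r-\beta^2\big)\label{Mass}\\
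&=\sin^nr\,\Big(\phi^2-\phi^q+\frac4{n-2}\phi p\cot r
-\frac4{(n-2)^2}p^2\Big).\nonumber
\end{align}
Differentiate the last expression and use
$p'=-mp\cot r+a(\phi^{q-1}-\phi)$. All terms cancel when $\phi'=-p$. In
general we obtain
\begin{equation}\label{MassDer}
\mathcal M'=2\phi\sin^nr\,(\phi'+p)\,Z,\qquad
Z=1-\frac n{n-2}w^2+\beta\cot r .
\end{equation}
The function $Z$ is continuous on $(0,R]$, but it may change sign.

\medskip\noindent\textbf{Step 1: the choice of a level.}
We claim that there is $r_1\in(0,R]$ with
\begin{equation}\label{Level}
\rho(r_1)<1,\qquad \sigma(r_1)\leq-\sqrt{1-\rho(r_1)^2},\qquad
\mathcal M>0\ \text{ on }(r_1,R].
\end{equation}
As $r\to0$, we have $\mathcal M\to0$ and $\beta\cot r\to(w(0)^2-1)/2$. So $Z<0$
near $0$, and \eqref{MassDer} shows that $\mathcal M\leq0$ near $0$. Let $r_1$
be the largest $r\in(0,R]$ with $\mathcal M(r)\leq0$.

If $r_1=R$, then $w(r_1)=1$ and $\beta(r_1)>0$. So \eqref{Mass} gives
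$\beta\geq2\cot R$ at $r_1$. Hence $\sigma(r_1)\leq-\cos R$, while
$\rho(r_1)=\sin R$.

If $r_1<R$, then $\mathcal M(r_1)=0$. Also $Z(r_1)\geq0$, since otherwise
$\mathcal M$ would be nonincreasing near $r_1$. Suppose that
$\sigma(r_1)\geq0$, that is, $\beta\leq\cot r$ at $r_1$. Then at $r_1$ we have
\[
w^2=1+\beta(2\cot r-\beta)\geq1+\beta\cot r,
\]
which gives $Z(r_1)<0$. This is a contradiction. So $\sigma(r_1)<0$, and
$\rho^2+\sigma^2=1$ at $r_1$. The claim holds in both cases.

\medskip\noindent\textbf{Step 2: gluing a cap.}
Take the M\"obius dilation of $\Sp^n$ that fixes the two poles and maps the
sphere $\{r=r_1\}$ to the sphere $\{r=\pi-\arcsin\rho(r_1)\}$. Write the
pulled-back round metric as $\xi(r)^{4/(n-2)}g_{\Sp^n}$. Then
$-\Delta\xi=a(\xi^{q-1}-\xi)$ and $\xi(r_1)=\phi(r_1)$. In this metric the
region $\{r>r_1\}$ has volume $\mathcal C(\rho(r_1))$. The derivative of the
radius $\xi^{2/(n-2)}\sin r$ with respect to arc length, at $r_1$, is
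\[
\cos r_1+\frac2{n-2}\,\frac{\xi'(r_1)}{\xi(r_1)}\sin r_1
=-\sqrt{1-\rho(r_1)^2}.
\]
Comparison with \eqref{Level} gives $-\xi'(r_1)\leq p(r_1)$.

Let $\tilde\phi$ be the function on $\Sp^n$ that equals $\phi$ for $r\leq r_1$
and $\xi$ for $r\geq r_1$. By \eqref{ODE} we have $(\phi')^2\leq-\phi'p$.
Integrating by parts,
\begin{align*}
\int_0^{r_1}(\phi')^2\sin^mr\,\ud r
&\leq-\phi(r_1)p(r_1)\sin^mr_1+a\int_0^{r_1}(\phi^q-\phi^2)\sin^mr\,\ud r,\\
\int_{r_1}^\pi(\xi')^2\sin^mr\,\ud r
&=-\xi(r_1)\xi'(r_1)\sin^mr_1+a\int_{r_1}^\pi(\xi^q-\xi^2)\sin^mr\,\ud r .
\end{align*}
The two boundary terms have a nonpositive sum. Together with the sharp Sobolev
inequality on $\Sp^n$, this yields
\[
a|\Sp^n|^{2/n}\Big(\int_{\Sp^n}\tilde\phi^q\Big)^{2/q}
\leq\int_{\Sp^n}|\nabla\tilde\phi|^2+a\tilde\phi^2
\leq a\int_{\Sp^n}\tilde\phi^q .
\]
Therefore
\begin{equation}\label{AtLevel}
\mathcal V(r_1)+\mathcal C(\rho(r_1))=\int_{\Sp^n}\tilde\phi^q\geq|\Sp^n| .
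\end{equation}

\medskip\noindent\textbf{Step 3: from $r_1$ to $R$.}
On $(r_1,R]$ we have $\mathcal M>0$, so $\rho<1$ and
$\sigma>-\sqrt{1-\rho^2}$. Also $\mathcal V'=|\Sp^m|w\rho^m$ and
$\mathcal C'(\rho)=|\Sp^m|\rho^m/\sqrt{1-\rho^2}$. By \eqref{Slope},
\[
\frac{\ud}{\ud r}\big(\mathcal V+\mathcal C(\rho)\big)
\geq|\Sp^m|\,w\rho^m\Big(1+\frac{\sigma}{\sqrt{1-\rho^2}}\Big)>0
\quad\text{a.e. on }(r_1,R).
\]
Since $\rho(R)=\sin R$, inequality \eqref{Goal} follows from \eqref{AtLevel}.
This proves Theorem \ref{Thm3}.\qed

\section{Appendix}

Here we collect the properties of minimizers used in Sections \ref{Sec3} and
\ref{Sec4}. Extend $(M,g)$ smoothly across its boundary to a manifold $M'$,
and compute perimeters in $M'$. For a set $E$ of finite perimeter,
$\partial E$ denotes the support of its perimeter measure, and $H$ is taken
with respect to the outward normal.

\begin{lem}\label{LemReg}
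Let $M$ be as in Theorem \ref{Thm1} or \ref{Thm2}. Let $\mathcal O\subset M$ be
relatively open, let $\psi$ be Lipschitz, and let $E\subset M$ be a bounded set
of finite perimeter. Let $J$ be Lipschitz near $|E|$, with left and right
derivatives $J'_-$ and $J'_+$ at $|E|$. Suppose that $E$ minimizes
\[
|\partial F|-J(|F|)+\int_F\psi
\]
among the sets $F\subset M$ with $F\triangle E\Subset\mathcal O$. Put
$\Sigma=\mathcal O\cap\partial E$. Then the following hold.
\begin{itemize}
\item[(i)] Outside a relatively closed set $\mathcal Z$ of Hausdorff dimension
at most $n-8$, $\Sigma$ is a hypersurface of class
$C^1\cap W^{2,s}_{\mathrm{loc}}$ for all $s<\infty$. It has locally bounded
generalized mean curvature throughout $\mathcal O$.
\item[(ii)] Almost everywhere, we have $mH+\psi\leq J'_-$ on $\Sigma$,
$mH+\psi\geq J'_+$ on $\Sigma\setminus\partial M$, and $H\geq0$ on
$\Sigma\cap\partial M$.
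\item[(iii)] Inequality \eqref{Sobolev}, with $\ell=m$, holds on $\Sigma$ for
all Lipschitz functions with compact support in $\mathcal O$.
\end{itemize}
\end{lem}

\begin{proof}
(i) Let $F\subset M'$ differ from $E$ only in a small ball centered at a point
of $\mathcal O$. Apply the divergence theorem on $F\setminus M$ to the gradient
of the signed distance to $\partial M$. This gives
\[
|\partial(F\cap M)|\leq|\partial F|+C|F\setminus M| .
\]
Comparing $E$ with $F\cap M$, we get
$|\partial E|\leq|\partial F|+\Lambda|E\triangle F|$, with $\Lambda$ locally
bounded. So $E$ is a local $\Lambda$-minimizer of the perimeter in $M'$. In
particular, its generalized mean curvature is locally bounded. The regularity
theory for such sets (see \cite[Part III]{Maggi} and, for Riemannian
manifolds, \cite{Morgan}) shows that $\Sigma$ is $C^{1,\alpha}$ outside a set
$\mathcal Z$ as stated. It also gives $|\Sigma\cap B_r|\leq Cr^m$ locally. Near
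a regular point, $\Sigma$ is a graph that solves the mean curvature equation
with a bounded right side. So it is of class $W^{2,s}$ for every $s<\infty$.

(ii) Vary such a graph by a smooth compactly supported function of one sign.
Inward variations are always admissible, and they give the first inequality.
Outward variations are admissible away from $\partial M$, and they give the
second. On $\Sigma\cap\partial M$ the outward normals of $E$ and $M$ agree, and
the second derivatives of the two graphs agree almost everywhere. So there $H$
is the mean curvature of $\partial M$.

(iii) Suppose first that $f$ vanishes near $\mathcal Z$. Move the relevant
compact piece of $\Sigma\setminus\mathcal Z$ slightly into the interior of $M$
by the flow of a smooth vector field. Then approximate it by smooth
hypersurfaces in $C^1\cap W^{2,2}$. Proposition \ref{ProSob} applies to these,
and every term in \eqref{Sobolev} passes to the limit.

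In general, $\mathcal Z$ has zero $(m-2)$-dimensional measure. Given $\e>0$,
cover $\mathcal Z\cap\operatorname{supp}f$ by finitely many balls
$B_{r_i}(x_i)$ with $r_i<\e$ and $\sum r_i^{m-2}<\e$. Let $0\leq\chi_i\leq1$
vanish on $B_{r_i}(x_i)$, equal $1$ outside $B_{2r_i}(x_i)$, and have Lipschitz
constant $1/r_i$. For $\chi=\min_i\chi_i$, the area bound gives
\[
\int_\Sigma|\nabla\chi|^2+|\Sigma\cap\{\chi\neq1\}|\leq C\e .
\]
Apply \eqref{Sobolev} to $\chi f$ and let $\e\to0$.
\end{proof}

\end{document}
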